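\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\jap}[1]{\langle #1\rangle}
\def\divv{{\rm div}\,}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Splitting and the Navier-Stokes-Fourier limit]{Splitting up method and the Navier-Stokes-Fourier limit of a particle gas with random hard-sphere collisions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
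We prove a diffusive hydrodynamic limit for a gas of $N$ particles in the continuum. The dynamics is the Lie-Trotter product of free flight and of random hard-sphere collisions in small cells, that is, Bird's direct simulation Monte Carlo method. It conserves mass, momentum and the usual kinetic energy, and velocities are not truncated. The limit is the 3D incompressible Navier-Stokes-Fourier system with viscous heating, for as long as its solution is smooth, with no smallness assumption. The Knudsen number may be a power $N^{-a}$ of the number of particles. We obtain an algebraic speed of convergence in probability for the velocity when $a<1/5$, and for the density and the energy when $a<1/10$. The viscosity and the heat conductivity are given exactly as functions of the time step. The proof is a relative entropy estimate, localized on events which the collision step leaves invariant.
\end{abstract}

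\maketitle

\section{Introduction}\label{sec-intro}

On the torus $\T^3=\R^3/\mathbb{Z}^3$, consider the Navier-Stokes Equations
\begin{equation}\label{NS}
\partial_t u+(u\cdot\nabla)u+\nabla(\rho+\theta)=\nu\Delta u,\qquad \divv u=0,
\end{equation}
for $t\in[0,T]$, together with the heat equation with viscous heating
\begin{equation}\label{Fourier}
(\partial_t+u\cdot\nabla)\Big(\frac32\theta-\rho\Big)=\kappa\Delta\theta+\frac{\nu}{2}\,|\nabla u+\nabla u^{T}|^2
\end{equation}
and the conservation of mass
\begin{equation}\label{mass}
\int_{\T^3}\rho(t,x)\,dx=0 .
\end{equation}
The unknowns are the velocity $u$ and the fluctuations $\rho$, $\theta$ of the density and of the temperature. The constants $\nu$ and $\kappa$ are the viscosity and the heat conductivity. The system describes a monatomic gas with density $1+\eps^2\rho$, velocity $\eps u$ and temperature $1+\eps^2\theta$, when the Mach and Knudsen numbers are both of order $\eps$. Bardos, Levermore, Ukai and Yang \cite{BLUY} derived it formally from kinetic equations.

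For smooth data, \eqref{NS} has a smooth solution on some time interval, and on every interval if the data are small or two-dimensional; see \cite{Temam}. Once $u$ and the pressure gradient are known, \eqref{Fourier}-\eqref{mass} is a linear parabolic problem for $\theta$.

A long-standing problem is to derive viscous fluid equations from a system of particles which move in the continuum and have the physical conservation laws. One wants a regime where the mean free path is as small as a power of $1/N$, as it is in a real gas. Let us recall what is known.

Esposito, Marra and Yau \cite{EMY} and Quastel and Yau \cite{QY} derived the incompressible Navier-Stokes Equations from stochastic lattice gases, and a thermal lattice gas was treated in \cite{BEM}. In these models there are finitely many velocities. In the continuum, Olla, Varadhan and Yau \cite{OVY} obtained the Euler equations from Hamiltonian dynamics with noise. Their time scale is too short for viscosity to appear. They also had to modify the kinetic energy, because the entropy does not control the energy current, which is cubic in the velocity.

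A second route goes through kinetic theory. Lachowicz and Pulvirenti \cite{LP} followed it to reach the Euler equations from a gas with random collisions. Deng, Hani and Ma \cite{DHM} reached the incompressible Navier-Stokes-Fourier equations from Newtonian hard spheres. On this route the particle system is first compared with a kinetic equation, with constants which grow at least exponentially in the number of collisions per particle. In \cite{DHM} that number is at most a power of $\log\log N$.

We study the spatially inhomogeneous Kac gas in its time-split form, which is Bird's direct simulation Monte Carlo method (DSMC) \cite{Bird}. Wagner \cite{Wagner} proved its convergence as $N\to\infty$ with the other parameters fixed; see \cite{BP} for a review and for rates for related spatially homogeneous schemes. Hydrodynamic scalings of this gas were discussed formally by Butt\`a, Pulvirenti and Simonella \cite{BPS}.

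Our aim is to pass directly from this gas to \eqref{NS}-\eqref{mass}. Let $h$ be the size of the cells, $m=Nh^3$ the mean number of particles per cell, and $s$ the time step in units of the mean free time. Let $\rho^N$, $u^N$, $e^N$ be the rescaled cell averages of mass, momentum and energy. If the particles are initially sampled from the local Maxwellian, Theorem \ref{th-speed} gives, uniformly on the time grid,
\begin{align*}
\E\|u^N-u\|_{L^1}&\le \eps^{-o(1)}\Big(\eps^2+\frac h\eps+\frac1{\eps\sqrt m}\Big),\\
\E\|\rho^N-\rho\|_{L^1}+\E\big\|e^N-\tfrac12|u|^2-\tfrac32\theta\big\|_{L^1}&\le \eps^{-o(1)}\Big(\eps+\frac h{\eps^2}+\frac1{\eps^2\sqrt m}\Big).
\end{align*}
The last terms have the size of the central limit fluctuations in one cell. Hence one may take $\eps=N^{-a}$, and the gas is then followed for about $N^{2a}$ mean free times. To our knowledge, this is the first derivation of the Navier-Stokes Equations and of Fourier's law in such a regime for a continuum gas which conserves momentum and the unmodified kinetic energy. The coefficients $\nu_s,\kappa_s$ are given by \eqref{coeff}. They differ from the Chapman-Enskog values by a term of order $s^2$, as predicted in \cite{Hadj} and observed in \cite{GW}.

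The scope of the result is limited in four ways. Collisions are random, whereas they are Newtonian in \cite{DHM}. The number $m$ tends to infinity, whereas the interaction range is fixed in \cite{EMY,QY}. The limit solution is smooth. Finally, temperature fluctuations are of order $\eps^2$, which is the order of viscous heating; we do not treat those of order $\eps$.

The strategy comes from the work of Bessaih, Brze\'zniak and Millet \cite{BBM} on the splitting up method for the 2D stochastic Navier-Stokes Equations. They estimate the deterministic step and the stochastic step separately, link the two through an auxiliary object, and control the quadratic term by a localization whose level is tracked in the Gronwall constant. In \cite{BM} that level is tuned to the mesh. Here the error is a relative entropy, following Yau \cite{Yau}, and the splitting is what makes the localization effective. The number of collisions in a crowded cell is quadratic in its population, so the entropy does not control it. However, the mass and the energy of a cell are constant during a collision step. We can therefore localize each cell for a whole step, and estimate the exceptional cells from the two ends of the step without counting their collisions. Large velocities are cut off, in the auxiliary density only, at the level $V=|\log\eps|^{3/5}$. This makes Gaussian tails negligible and keeps the Gronwall factor $e^{CV^{5/4}}$ below every power of $1/\eps$.

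Several tools are borrowed. The auxiliary density is a truncated expansion in the spirit of \cite{DEL}. To build it we use the half-sum of the states before and after collision, a device of lattice Boltzmann methods \cite{Dellar}. Lemma \ref{lem-loc} is a localized version, for unbounded kernels, of the exponential estimates of \cite{JW,LLN}. Lemma \ref{lem-prod} is a standard variational bound.

Section \ref{sec2} presents the collision operator, the assumptions and the scheme. Section \ref{sec3} contains a priori estimates for laws of finite entropy. Section \ref{sec4} constructs the auxiliary density. Section \ref{sec5} proves the entropy estimate and deduces the speed of convergence in probability.

Throughout, $C$ and $\gamma$ are positive constants whose values may vary. They depend only on $s$, $T$ and the solution of \eqref{NS}-\eqref{mass}. We write $O(\eps^\infty)$ for a quantity which is $O(\eps^n)$ for every $n$.

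\section{Preliminaries and assumptions}\label{sec2}

\subsection{Functional setting}

Let $M(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$ and $\jap v=(1+|v|^2)^{1/2}$. Let $d\sigma$ be the uniform probability on the unit sphere, and put
\[
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad v_*'=\frac{v+v_*}2-\frac{|v-v_*|}2\sigma .
\]
For a function $\chi$ of $z=(x,v)$, or of $v$ alone, we write
\[
[\chi]=\chi(x,v')+\chi(x_*,v_*')-\chi(x,v)-\chi(x_*,v_*).
\]
The hard-sphere collision operator and its linearization are
\begin{align*}
Q(f,f)(v)&=\iint|v-v_*|\big(f(v')f(v_*')-f(v)f(v_*)\big)\,d\sigma\,dv_*,\\
L&=L_M,\qquad\text{where}\quad L_\mu\psi(v)=-\iint|v-v_*|\,\mu(v_*)\,[\psi]\,d\sigma\,dv_* .
\end{align*}
Let $\Gamma$ be the symmetric bilinear map such that $\Gamma(\psi,\psi)=M^{-1}Q(M\psi,M\psi)$. Then $Q(f,f)=M(-L\psi+\Gamma(\psi,\psi))$ for $f=M(1+\psi)$.

Denote by $(\cdot,\cdot)$ the inner product of $L^2(M\,dv)$. The operator $L$ is self-adjoint and nonnegative in this space, and commutes with the action of $O(3)$. Its kernel is spanned by $1$, $v$ and $e(v)=(|v|^2-3)/2$. If $\Pi$ is the orthogonal projection on this kernel, then $\Pi\Gamma=0$. We refer to \cite{CIP} for these facts.

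We need one result on the semigroup. It is the case of the space $L^1(\jap v^q)$ in \cite[Theorem 4.2]{GMM}, applied to functions which do not depend on $x$.

\begin{theorem}[Gualdani, Mischler, Mouhot]\label{th-GMM}
For every $q>2$ there exist $C_q,\gamma_q>0$ such that, for $\psi\in L^2(M\,dv)$ and $r\ge0$,
\[
\int|e^{-rL}(1-\Pi)\psi|\,\jap v^qM\,dv\le C_qe^{-\gamma_qr}\int|\psi|\,\jap v^qM\,dv .
\]
\end{theorem}

Put $\|\psi\|_q=\operatorname{ess\,sup}\jap v^{-q}|\psi|$. Since $L$ is self-adjoint, duality gives
\begin{equation}\label{decay}
\|e^{-rL}(1-\Pi)\psi\|_q\le C_qe^{-\gamma_qr}\|\psi\|_q,\qquad q>2 .
\end{equation}
It is also clear that $\|L\psi\|_{q+1}\le C_q\|\psi\|_q$. Let $\cS$ be the space of smooth functions of $v$ all of whose derivatives grow at most polynomially, and let $\cS_0=(1-\Pi)\cS$.

\begin{lemma}\label{lem-smooth}
The maps $L$ and $\Gamma$ send $\cS$ and $\cS\times\cS$ into $\cS_0$. If $\psi\in\cS_0$, then $\psi_r=e^{-rL}\psi\in\cS_0$, and each derivative of $\psi_r$ decays exponentially in some norm $\|\cdot\|_q$. The constants depend only on polynomial bounds for finitely many derivatives of $\psi$.
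\end{lemma}

\begin{proof}
Let $\tau_y$ be the translation by $y$, with $0<|y|\le1$, and let $d=(\tau_y-1)/|y|$. The collision rule commutes with translations, so
\[
d(L_\mu\psi)=L_\mu d\psi+L_{d\mu}\tau_y\psi .
\]
A similar rule holds for $\Gamma$, and this gives the first claim.

Let $d^{(n)}$ be a product of $n$ such difference quotients. We show by induction that $d^{(n)}\psi_r$ decays exponentially in some norm $\|\cdot\|_q$, uniformly in the increments. For $n=0$ this is \eqref{decay}. For $n\geq1$ we have $\partial_rd^{(n)}\psi_r=-Ld^{(n)}\psi_r+S_r$, where $S_r$ contains at most $n-1$ differences of $\psi_r$. By the induction hypothesis $S_r$ decays exponentially. Duhamel's formula and \eqref{decay} then give the claim for $(1-\Pi)d^{(n)}\psi_r$. Moving the differences onto the Gaussian shows that the coefficients of $\Pi d^{(n)}\psi_r$ are bounded by $C_n\|\psi_r\|_q$. This completes the induction, and the lemma follows.
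\end{proof}

Fix $s>0$. By Lemma \ref{lem-smooth}, the operators
\[
(1-e^{-sL})^{-1}=\sum_{n\ge0}e^{-nsL},\qquad R=s(1-e^{-sL})^{-1}-\frac s2=\frac s2\coth\frac{sL}2
\]
map $\cS_0$ into itself. The entries of $A(v)=v\otimes v-\frac13|v|^2I$ and $B(v)=(e(v)-1)v$ belong to $\cS_0$. Define the positive numbers
\begin{equation}\label{coeff}
\nu_s=\frac1{10}\sum_{i,j}(A_{ij},RA_{ij}),\qquad \kappa_s=\frac13\sum_i(B_i,RB_i).
\end{equation}
By isotropy,
\begin{equation}\label{iso}
(A_{ij},RA_{kl})=\nu_s\big(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}-\tfrac23\delta_{ij}\delta_{kl}\big),\qquad (B_i,RB_j)=\kappa_s\delta_{ij}.
\end{equation}

A configuration is a finite sum $\eta=\sum_i\delta_{(x_i,v_i)}$ on $\T^3\times\R^3$, and $\eta(a)=\sum_ia(x_i,v_i)$. For a positive integrable $g$, let $\mathbb{P}_g$ be the law of the Poisson process with intensity $Ng\,dx\,dv$, and let $\E_g$ be its expectation. If $F$ is a law on configurations, $H(F|g)$ denotes its relative entropy with respect to $\mathbb{P}_g$.

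\subsection{Assumptions on the limit system and on the data}

\noindent{\bf Assumption (F):} $(\rho,u,\theta)$ is a $C^\infty$ solution of \eqref{NS}-\eqref{mass} on $[0,T]\times\T^3$, with $\nu=\nu_s$ and $\kappa=\kappa_s$.

\smallskip
With the fields evaluated at $t=0$, define the local Maxwellian
\[
\mathcal M(x,v)=\frac{1+\eps^2\rho}{(2\pi(1+\eps^2\theta))^{3/2}}\exp\Big(-\frac{|v-\eps u|^2}{2(1+\eps^2\theta)}\Big).
\]

\noindent{\bf Assumption (P):} $N$ and $1/h$ are integers, $h\le\eps$ and $m:=Nh^3\ge1$. The law $F_0$ of the initial configuration $\eta_0$ satisfies $H_0:=H(F_0|\mathcal M)\le N$.

\begin{remark}\label{rem-iid}
The main example consists of exactly $N$ independent particles with density $\mathcal M$. Its law is $\mathbb{P}_{\mathcal M}$ conditioned on having $N$ points. Hence $H_0=-\log(e^{-N}N^N/N!)\le1+\frac12\log N$. Since $N\ge h^{-3}$, we have $H_0/N\le Ch^2$.
\end{remark}

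\subsection{Description of the scheme}\label{sec-scheme}

Divide $\T^3$ into cubic cells $D$ of side $h$ and centre $x_D$. Let $\eta_D$ be the restriction of $\eta$ to $D\times\R^3$. Put $t_k=ks\eps^2$; we only consider indices with $t_k\le T$. The configuration $\eta_k$ is obtained from $\eta_{k-1}$ as follows.

\smallskip
\noindent{\bf Step 1} (deterministic). Each $x_i$ is replaced by $x_i+s\eps v_i$.

\noindent{\bf Step 2} (stochastic). Positions are frozen for a time $s$. During this time, each pair $\{i,j\}$ of particles in the same cell collides at rate $|v_i-v_j|/m$. At a collision $(v_i,v_j)$ is replaced by $(v_i',v_j')$, with $\sigma$ uniformly distributed.

\smallskip
This is DSMC with exponential waiting times, for the equation $\eps^2\partial_tf+\eps v\cdot\nabla_xf=Q(f,f)$. Let $F_k$ be the law of $\eta_k$. For $x\in D$, the rescaled fields are
\[
\rho_k^N(x)=\frac{\eta_{k,D}(1)-m}{m\eps^2},\qquad u_k^N(x)=\frac{\eta_{k,D}(v)}{m\eps},\qquad e_k^N(x)=\frac{\eta_{k,D}(e)}{m\eps^2}.
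\]

Let $\cG$ be the generator of Step 2. It is reversible for $\mathbb{P}_M$, because a collision resamples a pair conditionally on its momentum and energy, at a rate which depends only on these. For $X=\eta_D(\chi)$ we have
\begin{equation}\label{gen}
\begin{split}
\cG X&=\frac1{2m}\,\eta_D^{\otimes2}\Big(|v-v_*|\int[\chi]\,d\sigma\Big),\\
e^{-X}\cG e^X&=\frac1{2m}\,\eta_D^{\otimes2}\Big(|v-v_*|\int\big(e^{[\chi]}-1\big)\,d\sigma\Big).
\end{split}
\end{equation}

\section{A priori estimates for laws of finite entropy}\label{sec3}

We call $g$ \emph{admissible} if $0<g(x,v)\le e^{-|v|^2/3}$. For a constant $C_1\ge4$, to be fixed in Proposition \ref{prop-g}, set
\[
V=|\log\eps|^{3/5},\qquad \alpha=V^{C_1}(\eps^3+h),\qquad w(v)=\jap v^2\big(\alpha+1_{\{|v|\ge V/2\}}\big).
\]
From now on $\eps$ is small; in particular $\alpha\le1$. Note that $e^{-\gamma V^2}=O(\eps^\infty)$. We measure errors by
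\[
\cE(F|g)=H(F|g)+N\alpha^2+\frac Nm .
\]
We shall use the entropy inequality and the Laplace transform of the Poisson process:
\begin{gather}
\E_FX\le H(F|g)+\log\E_ge^X,\label{ent}\\
\log\E_ge^{\eta(a)-N\int ag}=N\int(e^a-1-a)g\le\frac N2\int a^2e^{|a|}g .\label{laplace}
\end{gather}
In the next two lemmas $g$ is admissible, $H(F|g)<\infty$, and $\tilde\eta=\eta-Ng\,dx\,dv$.

\begin{lemma}\label{lem-lin}
Let $|a(x,v)|\le\omega\,w(v)$ for some $\omega>0$.

(i) We have $|\E_F\,\tilde\eta(a)|\le C\omega\,\cE(F|g)$.

(ii) If $\omega\le1/16$, then $\cE(F|ge^a)\le(1+C\omega)\,\cE(F|g)$.
\end{lemma}

\begin{proof}
We have $w/16\le\jap v^2/8$ and
\[
\int w^2e^{\jap v^2/8}g\le C\big(\alpha^2+e^{-V^2/40}\big)\le C\alpha^2 .
\]
Part (i) follows from \eqref{ent} and \eqref{laplace} with $X=\pm\tilde\eta(a)/(16\omega)$. The formula for the density of $\mathbb{P}_{ge^a}$ with respect to $\mathbb{P}_g$ gives
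\[
H(F|ge^a)-H(F|g)=-\E_F\,\tilde\eta(a)+N\int(e^a-1-a)g .
\]
The last term is at most $CN\omega^2\alpha^2$, so (ii) follows from (i).
\end{proof}

We now define the localization. Let
\begin{equation}\label{OmegaD}
W_D=\eta_D(\jap v^2),\qquad \Omega_D=\{W_D\le\Lambda m\},\qquad \Lambda=16\int e^{\jap v^2/8-|v|^2/3}\,dv .
\end{equation}
Both $W_D$ and $1_{\Omega_D}$ are constant during Step 2.

\begin{lemma}\label{lem-loc}
(i) We have $\E_F\sum_DW_D1_{\Omega_D^c}\le C\,\cE(F|g)$.

(ii) For each cell, let $K_D(z,z_*)$ be a symmetric kernel which vanishes for $z=z_*$ and satisfies $|K_D|\le\jap v^2\jap{v_*}^2$. Then
\[
\E_F\sum_D1_{\Omega_D}\frac1m\big|\tilde\eta_D^{\otimes2}(K_D)\big|\le C\,\cE(F|g).
\]
\end{lemma}

\begin{proof}
There are $N/m$ cells, and they are independent under $\mathbb{P}_g$. By \eqref{ent}, it is enough to bound a fixed exponential moment of each summand under $\mathbb{P}_g$, uniformly in $m$.

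(i) We have $\E_ge^{W_D/8}\le e^{\Lambda m/16}$. Hence
\[
\E_g\exp\big(W_D1_{\Omega_D^c}/16\big)\le1+\E_ge^{W_D/8-\Lambda m/16}\le2 .
\]

(ii) We use decoupling. Put $U=m^{-1}\tilde\eta_D^{\otimes2}(K_D)$. Tossing a fair coin for each particle splits $\eta_D$ into two independent Poisson processes $\eta'$, $\eta''$ of intensity $\frac12Ng1_D$. Let $\tilde\eta'$, $\tilde\eta''$ be their centred versions. As $K_D$ vanishes on the diagonal,
\[
U=\frac4m\,\E\big[\tilde\eta'(\jap v^2X)\,\big|\,\eta\big],\qquad X(z)=\jap v^{-2}\,\tilde\eta''\big(K_D(z,\cdot)\big).
\]
The event $\Omega''=\{\eta''(\jap v^2)\le\Lambda m\}$ contains $\Omega_D$, and on $\Omega''$ we have $|X|\le2\Lambda m$.

Let $\pi$ be the probability on $D\times\R^3$ with density proportional to $\jap v^4e^{\jap v^2/8-|v|^2/3}$, and let $|\beta|\le1/(64\Lambda)$. We apply Jensen's inequality, then \eqref{laplace} for $\eta'$, then Jensen's inequality again:
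\begin{align*}
\E_g1_{\Omega_D}e^{\beta U}&\le\E\,1_{\Omega''}\exp\Big(\frac{4\beta}m\tilde\eta'(\jap v^2X)\Big)
\le\E\,1_{\Omega''}\exp\Big(\frac{C\beta^2}m\int X^2d\pi\Big)\\
&\le\sup_z\E\,1_{\{|X(z)|\le2\Lambda m\}}\exp\Big(\frac{C\beta^2}mX(z)^2\Big).
\end{align*}
By \eqref{laplace}, $\E e^{tX(z)}\le e^{Cmt^2}$ for $|t|\le1/8$. Therefore $\mathbb{P}(|X(z)|\ge y)\le2e^{-\gamma y^2/m}$ for $0\le y\le2\Lambda m$. The last expectation above is thus bounded when $|\beta|$ is a small constant. Using both signs of $\beta$, we get $\E_g\exp(|\beta|1_{\Omega_D}|U|)\le C$.
\end{proof}

The last estimate of this section concerns the entropy produced in Step 2.

\begin{lemma}\label{lem-prod}
Let $F^r$, $0\le r\le s$, be the laws of the process with generator $\cG$, and assume $H(F^0|M)<\infty$. Let $\Theta_r=\sum_D1_{\Omega_D}\eta_D(a_r)$, where $a_r(z)$ is bounded and measurable. Then
\[
H(F^r|M)-H(F^0|M)\le\int_0^r\E_{F^{r'}}\big[\cG\Theta_{r'}+e^{-\Theta_{r'}}\cG e^{\Theta_{r'}}\big]\,dr' .
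\]
\end{lemma}

\begin{proof}
Let $p_r=dF^r/d\mathbb{P}_M$. Let $\mathcal J(d\eta,d\eta')$ be $\mathbb{P}_M(d\eta)$ times the jump rate from $\eta$ to $\eta'$. By reversibility, $\mathcal J$ is symmetric.

Suppose first that $p_0$ is supported by the invariant set $\{\eta(\jap v^2)\le n\}$, where the rates are bounded, and takes values in $[1/n,n]$ there. Write $p=p_r(\eta)$, $p'=p_r(\eta')$ and $y=\Theta_r(\eta')-\Theta_r(\eta)$. Since $\log(p'/p)\le y+e^{-y}p'/p-1$,
\begin{align*}
\frac d{dr}\int p_r\log p_r\,d\mathbb{P}_M=\int p\log\frac{p'}p\,d\mathcal J&\le\int(py+p'e^{-y}-p)\,d\mathcal J\\
&=\int p\,(y+e^y-1)\,d\mathcal J .
\end{align*}
This is the claim, and it did not use the normalization of $p_0$.

In general, truncate $p_0$ in this way and let $n\to\infty$. The initial entropies converge, and the densities at each time converge in $L^1$. The entropy is lower semicontinuous. The function $\cG\Theta_r+e^{-\Theta_r}\cG e^{\Theta_r}$ is bounded, thanks to the factors $1_{\Omega_D}$. Hence the inequality passes to the limit.
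\end{proof}

\section{The auxiliary density}\label{sec4}

We construct a one-particle density which follows both steps up to a small error. Write $c=v-\eps u(t,x)$ and $\partial_t^u=\partial_t+u\cdot\nabla$. The operators $L$, $\Gamma$, $\Pi$, $R$ act on the variable $c$. For functions of $(t,x,c)$, the derivatives $\partial_t$ and $\nabla$ are taken at fixed $c$. We denote by $\cO(\lambda)$ a function bounded by $C\lambda\jap c^C$.

\subsection{An expansion adapted to the splitting}

\begin{lemma}\label{lem-exp}
Let Assumption {\bf (F)} hold. There exist functions $\phi_r^i(t,x,c)$, for $i=0,1,2$ and $r\in[0,s]$, which do not depend on $\eps$ and all of whose derivatives are $\cO(1)$, with the following properties. First,
\begin{equation}\label{Piphi}
\phi_r^0=e^{-rL}\phi_0^0,\qquad \Pi\phi_r^0=\rho+\theta e,\qquad \Pi\phi_r^1=u^{(1)}\cdot c,\qquad \Pi\phi_r^2=0
\end{equation}
for a smooth vector field $u^{(1)}$, and $\|\phi_r^0(t,x,\cdot)\|_{9/4}\le C$. Second, $\phi_r=\phi_r^0+\eps\phi_r^1+\eps^2\phi_r^2$ satisfies
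\begin{equation}\label{coll-phi}
\partial_r\phi_r+L\phi_r=\eps^2\,\Gamma(\phi_r^0,\phi_r^0).
\end{equation}
Third, $f_r(t,x,v)=M(c)(1+\eps^2\phi_r)$ satisfies, for $|v|\le V$,
\begin{equation}\label{flight-f}
f_0(t+s\eps^2,x+s\eps v,v)-f_s(t,x,v)=M(c)\,\cO(\eps^5).
\end{equation}
\end{lemma}

\begin{proof}
Put $G=(f_s+f_0)/2$ and $J=(f_s-f_0)/s$. Let $\cT=\eps^2\partial_t+\eps v\cdot\nabla_x$, taken at fixed $v$. For a function $\varphi(t,x,c)$,
\begin{equation}\label{calT}
\begin{split}
M^{-1}\cT(M\varphi)={}&\eps\,c\cdot\nabla\varphi+\eps^2\partial_t^u\varphi\\
&+\big(\eps^2(c\cdot\nabla)u+\eps^3\partial_t^uu\big)\cdot(c-\nabla_c)\varphi ,
\end{split}
\end{equation}
where $M=M(c)$. In particular $\cT^4G=M\cO(\eps^5)$. We claim that \eqref{flight-f} follows from
\begin{equation}\label{JG}
J=\cT G-\frac{s^2}{12}\cT^3G+M\cO(\eps^5).
\end{equation}
Indeed, let $y(\tau)=G(t+\tau\eps^2,x+\tau\eps v,v)$. For $|v|\le V$, the factor $M(c)$ changes by a bounded ratio along this path. Under \eqref{JG}, the left side of \eqref{flight-f} equals
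\[
y(s)-y(0)-\frac s2\big(y'(s)+y'(0)\big)+\frac{s^3}{24}\big(y'''(s)+y'''(0)\big)+M\cO(\eps^5).
\]
The explicit part vanishes for cubic polynomials, so it is at most $C\sup|y''''|$. This proves the claim.

Write $\psi^i=(\phi_s^i+\phi_0^i)/2$ and $j^i=(\phi_s^i-\phi_0^i)/s$. Since $\divv u=0$, we have $c\cdot(c\cdot\nabla)u=A:\nabla u$. By \eqref{calT}, condition \eqref{JG} holds if
\begin{align*}
j^0&=A:\nabla u,\\
j^1&=c\cdot(\partial_t^uu+\nabla\psi^0),\\
j^2&=c\cdot\nabla\psi^1+\partial_t^u\psi^0+\big((c\cdot\nabla)u\big)\cdot(c-\nabla_c)\psi^0-\frac{s^2}{12}(c\cdot\nabla)^2j^0 .
\end{align*}
We take these formulas as definitions, together with
\[
\psi^0=\rho+\theta e-Rj^0,\qquad \psi^1=u^{(1)}\cdot c-Rj^1,\qquad u^{(1)}=-\nabla\Delta^{-1}\partial_t^u\rho .
\]
The field $u^{(1)}$ is well defined because of \eqref{mass}. We must check that $\Pi j^i=0$. This is clear for $j^0$.

By \eqref{iso}, $\Pi(c\cdot\nabla Rj^0)=\nu_s\,c\cdot\Delta u$. Since $ec=B+c$, equation \eqref{NS} gives
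\[
j^1=B\cdot\nabla\theta-(1-\Pi)(c\cdot\nabla Rj^0).
\]
Thus $j^1\in\cS_0$, and $\psi^1$ is well defined and odd in $c$.

The function $j^2$ is even in $c$, so it suffices to test it against $1$ and $e-1$. We use two remarks. First, an $O(3)$-invariant tensor of rank four is a combination of products of Kronecker symbols. Its contraction with $\nabla^3u$ is therefore a multiple of $\Delta\divv u=0$. This removes the last term of $j^2$ and the contribution of the last term of $j^1$. Second, for a polynomial vector field $Y(c)$, integration by parts gives $(1,Y\cdot(c-\nabla_c)\psi^0)=(\mathrm{div}_cY,\psi^0)$. The fields $(c\cdot\nabla)u$ and $(e-1)(c\cdot\nabla)u$ have divergences $0$ and $j^0$. Using \eqref{iso} and $(e,e)=3/2$, we obtain
\begin{align*}
(1,j^2)&=\divv u^{(1)}+\partial_t^u\rho=0,\\
(e-1,j^2)&=-\kappa_s\Delta\theta+\partial_t^u\Big(\frac32\theta-\rho\Big)-(j^0,Rj^0).
\end{align*}
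By \eqref{iso}, $(j^0,Rj^0)=\frac12\nu_s|\nabla u+\nabla u^T|^2$. So the second line vanishes by \eqref{Fourier}.

We can now define
\begin{align*}
\phi_r^i&=e^{-rL}\big(\Pi\psi^i-s(1-e^{-sL})^{-1}j^i\big),\qquad i=0,1,\\
\phi_r^2&=e^{-rL}(1-e^{-sL})^{-1}(n_s-sj^2)+n_r,
\end{align*}
where $n_r=\int_0^re^{-(r-r')L}\Gamma(\phi^0_{r'},\phi^0_{r'})\,dr'$. Then $\phi_s^i-\phi_0^i=sj^i$ for all $i$, and $\phi_s^i+\phi_0^i=2\psi^i$ for $i=0,1$. Hence \eqref{JG} holds, and \eqref{Piphi} and \eqref{coll-phi} are immediate.

Each $\phi^i_r$ is a finite sum of products of a smooth function of $(t,x)$ and a function of $(r,c)$. The bounds on derivatives thus follow from Lemma \ref{lem-smooth}. The bound on $\|\phi_r^0\|_{9/4}$ follows from \eqref{decay}, since $\|A\|_{9/4}<\infty$.
\end{proof}

\subsection{A priori estimates for the truncated density}

In order to start from a local Maxwellian we add an initial layer. For $k\ge0$ let
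\[
\phi_{k,r}=\phi_r(t_k)+\ell_{k,r},\qquad \ell_{k,r}=-e^{-(ks+r)L}(1-\Pi)\phi_0^0\big|_{t=0}.
\]
Then $\ell_{k,0}=\ell_{k-1,s}$. By Lemma \ref{lem-smooth}, $\ell_{k,r}$ and its first derivatives are $\cO(e^{-\gamma_0k})$ for some $\gamma_0>0$.

Let $\zeta(c)=\zeta_0(c/V)$, where $\zeta_0$ is smooth, $0\le\zeta_0\le1$, $\zeta_0=1$ on $\{|c|\le1\}$ and $\zeta_0=0$ on $\{|c|\ge2\}$. With $c=v-\eps u(t_k,x)$, the auxiliary density is
\begin{equation}\label{def-g}
g_{k,r}(x,v)=M(c)\big(1+\eps^2\zeta(c)\phi_{k,r}(x,c)\big)=:M(c)\,e^{\eps^2\chi_{k,r}(x,v)}.
\end{equation}
Recall that $\eps V^C\to0$, and that $\phi_r^0+\ell_{k,r}$ and $L(\phi_r^0+\ell_{k,r})$ are bounded in $\|\cdot\|_{9/4}$ and $\|\cdot\|_{13/4}$ respectively. Hence, for small $\eps$, the density $g_{k,r}$ is admissible and
\begin{equation}\label{chi}
\begin{gathered}
|\chi_{k,r}|\le C\jap v^{9/4}1_{\{|v|\le3V\}},\qquad |\partial_r\chi_{k,r}|\le C\jap v^{13/4}1_{\{|v|\le3V\}},\\
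|\nabla_x\chi_{k,r}|\le CV^{C_2}
\end{gathered}
\end{equation}
for some constant $C_2$. Finally, set
\begin{equation}\label{omega}
\omega_k=\eps^2V^{5/4}+V^{-1}e^{-\gamma_0k}.
\end{equation}
Then $\max_k\omega_k\to0$ as $\eps\to0$, and $\sum_{t_k\le T}\omega_k\le CV^{5/4}$.

\begin{proposition}\label{prop-g}
The constant $C_1\ge\max(4,C_2)$ can be chosen so that, for small $\eps$, $k\ge1$ and $r\in[0,s]$,
\begin{align}
|\log g_{0,s}-\log\mathcal M|&\le C\omega_0\,w,\label{res-init}\\
|\log g_{k,0}(x+s\eps v,v)-\log g_{k-1,s}(x,v)|&\le C\omega_k\,w,\label{res-flight}\\
|Q(g_{k,r},g_{k,r})-\partial_rg_{k,r}|/g_{k,r}&\le C\omega_k\,w,\label{res-coll}\\
\int\partial_rg_{k,r}\,dv&=O(\eps^\infty).\label{res-mass}
\end{align}
\end{proposition}

\begin{proof}
Since $\Pi\partial_r\phi_{k,r}=0$, only the cutoff contributes to \eqref{res-mass}, and its contribution is a Gaussian tail. For the other estimates we distinguish two regions. We shall use that
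\begin{equation}\label{logM}
\log\big(\mathcal M/M(c)\big)=\eps^2(\rho+\theta e(c))+O(\eps^4\jap v^2).
\end{equation}

{\bf Case 1:} $|v|\ge V/2$. It suffices to bound the left sides by $C\eps^2V^{5/4}\jap v^2$. For \eqref{res-init} this follows from \eqref{logM} and \eqref{chi}. For \eqref{res-flight} it follows from \eqref{chi}, because the two values of $c$ differ by at most $C\eps^2\jap v$. For \eqref{res-coll}, the term $\partial_r\log g_{k,r}$ is bounded by \eqref{chi}. Moreover, dropping the indices,
\begin{equation}\label{Qg}
\frac{Q(g,g)}g=\int K(v,v_*)g(v_*)\,dv_*,\qquad K=|v-v_*|\int\big(e^{\eps^2[\chi]}-1\big)\,d\sigma ,
\end{equation}
where all functions are taken at the same point $x$. Since $|\chi|\le CV^{5/4}\jap v$ and $\eps^2|\chi|\le1$, we have
\begin{equation}\label{boundK}
|K|\le C\eps^2V^{5/4}\jap v^2\jap{v_*}^2 .
\end{equation}
This gives the required bound.

{\bf Case 2:} $|v|<V/2$. Now the cutoffs at $v$ equal $1$, and $g/M(c)$ is close to $1$. It suffices to bound the left sides by $\cO(\eps^5+\eps^3e^{-\gamma_0k})$, with $k=0$ for \eqref{res-init}. Indeed, this is at most $C\omega_k\alpha$ when $C_1$ is large.

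For \eqref{res-init}, use \eqref{logM} and $\phi_{0,s}=\rho+\theta e+\cO(\eps)$. For \eqref{res-flight}, use \eqref{flight-f}. Since $\ell_{k,0}=\ell_{k-1,s}$, formula \eqref{calT} shows that the initial layer adds only $M\cO(\eps^3e^{-\gamma_0k})$.

For \eqref{res-coll}, let $f=M(c)(1+\eps^2\phi_{k,r})$. By \eqref{coll-phi},
\[
Q(f,f)-\partial_rf=\eps^4M\big(\Gamma(\phi_{k,r},\phi_{k,r})-\Gamma(\phi_r^0,\phi_r^0)\big)=M\cO(\eps^5+\eps^4e^{-\gamma_0k}).
\]
The integrands of $Q(f,f)$ and $Q(g,g)$ differ only if $|c|^2+|c_*|^2\ge V^2$, which forces $|c_*|\ge V/2$. Their difference therefore contributes $M\,O(\eps^\infty)$.
\end{proof}

\section{Speed of convergence}\label{sec5}

Throughout this section, Assumptions {\bf (F)} and {\bf (P)} hold. We first estimate the error produced by each of the two steps.

\begin{proposition}\label{prop-main}
There exists $\eps_0>0$ such that, for $\eps\le\eps_0$ and $k\ge1$,
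\begin{equation}\label{one-step}
\cE(F_k|g_{k,s})\le(1+C\omega_k)\,\cE(F_{k-1}|g_{k-1,s}).
\end{equation}
Consequently,
\begin{equation}\label{ent-bound}
\max_{t_k\le T}\cE(F_k|g_{k,s})\le e^{C|\log\eps|^{3/4}}\Big(H_0+N\Big(\eps^6+h^2+\frac1m\Big)\Big).
\end{equation}
\end{proposition}

\begin{proof}
Fix $k\ge1$, and write $g_r=g_{k,r}$, $\chi_r=\chi_{k,r}$ and $u=u(t_k)$. Let $F^r$ be the law of the configuration at time $r$ of the $k$-th collision step. Thus $F^0$ is the law just after the flight, and $F^s=F_k$.

\smallskip
\emph{The deterministic step.} Free flight is a bijection of $\T^3\times\R^3$ which preserves the Lebesgue measure. Hence $H(F^0|g_0)=H(F_{k-1}|g^*)$, where $g^*(x,v)=g_0(x+s\eps v,v)$. By \eqref{res-flight} and Lemma \ref{lem-lin}(ii),
\begin{equation}\label{step1}
\cE(F^0|g_0)\le(1+C\omega_k)\,\cE(F_{k-1}|g_{k-1,s}).
\end{equation}

\smallskip
\emph{Freezing the density in each cell.} For $x\in D$ put $\bar g_r(x,v)=g_r(x_D,v)$, $\bar\chi_r(x,v)=\chi_r(x_D,v)$ and $\bar c=v-\eps u(x_D)$. We keep the main variation inside the cell by setting
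\[
\xi(x,v)=\eps^{-1}\zeta(\bar c)\;\bar c\cdot\big((x-x_D)\cdot\nabla\big)u(x_D),\qquad g_r^\sharp=\bar g_r\,e^{\eps^2\xi}.
\]
Then
\begin{equation}\label{xi}
|\xi|\le C\frac h\eps\jap v1_{\{|v|\le3V\}},\qquad \int_D\xi(x,v)\,dx=0,
\end{equation}
and $\bar g_r$, $g_r^\sharp$ are admissible. We have
\[
\log\frac{g_r}{\bar g_r}=\eps\big(u(x)-u(x_D)\big)\cdot\bar c-\frac{\eps^2}2|u(x)-u(x_D)|^2+\eps^2(\chi_r-\bar\chi_r).
\]
Using \eqref{chi} and $h\le\eps$, we deduce
\begin{equation}\label{freeze}
|\log(g_r/g_r^\sharp)|\le C\eps^2w,\qquad |\log(\bar g_r/g_r^\sharp)|\le C\eps w .
\end{equation}
Put $Z(r)=\cE(F^r|g_r^\sharp)$ and $Z^*=\sup_{r\le s}Z(r)$. This is finite, because $H(\cdot|M)$ does not increase along the scheme and $\eta(\jap v^2)$ is conserved. By \eqref{freeze} and Lemma \ref{lem-lin}(ii),
\begin{equation}\label{barE}
\cE(F^r|\bar g_r)\le2Z^* .
\end{equation}
We shall prove that
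\begin{equation}\label{goal}
Z(r)\le Z(0)+C\omega_kZ^*,\qquad 0\le r\le s .
\end{equation}

\smallskip
\emph{Localization of the stochastic step.} We have
\[
H(F^r|g_r^\sharp)=H(F^r|M)-\E_{F^r}\,\eta\big(\log(g_r^\sharp/M)\big)+N\int(g_r^\sharp-M),
\]
where $M=M(v)$. Here $\log(g_r^\sharp/M)=\log(M(\bar c)/M(v))+\eps^2(\bar\chi_r+\xi)$. In each cell the first term is a fixed affine function of $v$, so its sum over the particles is conserved. By \eqref{res-mass} and \eqref{xi},
\[
N\Big|\int(g_r^\sharp-g_0^\sharp)\Big|\le N\,O(\eps^\infty)+CN\eps^2h^2\le C\omega_kZ^* .
\]
Next, $|\bar\chi_r+\xi|\le CV^{1/4}\jap v^2$. By Lemma \ref{lem-loc}(i), for every $r$,
\[
\eps^2\,\E_{F^r}\sum_D1_{\Omega_D^c}|\eta_D(\bar\chi_r+\xi)|\le C\omega_kZ^* .
\]
We use this at the two times $0$ and $r$, and this disposes of the exceptional cells. For the other cells, set
\[
\Psi_r=\eps^2\sum_D1_{\Omega_D}\eta_D(\bar\chi_r),\qquad \Xi=\eps^2\sum_D1_{\Omega_D}\eta_D(\xi),\qquad \Theta_r=\Psi_r+\frac12\Xi .
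\]
Apply Lemma \ref{lem-prod} to $\Theta_r$, and Dynkin's formula to $\Psi_r+\Xi$. We obtain
\begin{equation}\label{ZI}
Z(r)\le Z(0)+C\omega_kZ^*+\int_0^r\E_{F^{r'}}I_{r'}\,dr',
\end{equation}
where $I_r=e^{-\Theta_r}\cG e^{\Theta_r}-\frac12\cG\Xi-\partial_r\Psi_r$. Collisions do not change the factors $1_{\Omega_D}$, so \eqref{gen} gives
\[
I_r=\sum_D1_{\Omega_D}\Big(\frac1{2m}\eta_D^{\otimes2}(K+K')-\eta_D(\partial_r\log\bar g_r)\Big).
\]
Here $K$ is the kernel \eqref{Qg} at the point $x_D$, and
\[
K'=|v-v_*|\int\big(e^{y_1+y_2}-e^{y_1}-y_2\big)\,d\sigma,\qquad y_1=\eps^2[\bar\chi_r],\quad y_2=\frac{\eps^2}2[\xi].
\]

\smallskip
\emph{Estimate of $I_r$.} We have $|y_1|\le C\eps^2V^{9/4}$ and $|y_2|\le C\eps hV$. Write
\[
e^{y_1+y_2}-e^{y_1}-y_2=(e^{y_1}-1)y_2+e^{y_1}(e^{y_2}-1-y_2).
\]
Since $y_1$ does not depend on $(x,x_*)\in D^2$, the first term has zero average over $D^2$, by \eqref{xi}. Therefore
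\begin{equation}\label{boundK'}
|K'|\le C\eps^2\alpha\,|v-v_*|,\qquad \Big|\frac1{h^6}\iint_{D^2}K'\,dx\,dx_*\Big|\le C\eps^2\alpha^2\,|v-v_*| .
\end{equation}
Let $\tilde\eta=\eta-N\bar g_r\,dx\,dv$. For $z\in D\times\R^3$ put
\[
a'(z)=\frac1{h^3}\int_{D\times\R^3}K'(z,z_*)\bar g_r(z_*)\,dz_*,\qquad a=\frac{Q(\bar g_r,\bar g_r)-\partial_r\bar g_r}{\bar g_r}+a' .
\]
Expand $\eta_D^{\otimes 2}$ around its intensity, and use \eqref{Qg} and $\int Q(\bar g_r,\bar g_r)\,dv=0$. This gives $I_r=\sum_{i=1}^4T_i$, where
\begin{align*}
T_1&=\sum_D1_{\Omega_D}\frac1{2m}\tilde\eta_D^{\otimes2}(K+K'), & T_2&=\tilde\eta(a),\\
T_3&=-\sum_D1_{\Omega_D^c}\,\eta_D(a), & T_4&=N\int a\bar g_r-\frac N2\sum_D1_{\Omega_D}\int_{D\times\R^3}a'\bar g_r .
\end{align*}
The kernel $K+K'$ is symmetric and vanishes on the diagonal. By \eqref{boundK} and \eqref{boundK'}, it is bounded by $C\omega_k\jap v^2\jap{v_*}^2$. Lemma \ref{lem-loc}(ii) and \eqref{barE} yield $\E_{F^r}T_1\le C\omega_kZ^*$.

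By \eqref{res-coll} and \eqref{boundK'}, $|a|\le C\omega_kw$. Hence Lemma \ref{lem-lin}(i) and Lemma \ref{lem-loc}(i) yield $\E_{F^r}(T_2+T_3)\le C\omega_kZ^*$.

Finally, \eqref{res-mass} and the second bound in \eqref{boundK'} give $|T_4|\le CN\eps^2\alpha^2\le C\omega_kZ^*$. Inserting these bounds in \eqref{ZI} proves \eqref{goal}.

\smallskip
\emph{Conclusion.} As $\omega_k$ is small, \eqref{goal} implies $Z^*\le(1+C\omega_k)Z(0)$. By \eqref{freeze} and Lemma \ref{lem-lin}(ii), exchanging $g_r$ and $g_r^\sharp$ costs a factor $1+C\eps^2$. Therefore $\cE(F^s|g_s)\le(1+C\omega_k)\cE(F^0|g_0)$. Together with \eqref{step1}, this is \eqref{one-step}.

By \eqref{res-init} and Lemma \ref{lem-lin}(ii), $\cE(F_0|g_{0,s})\le2\cE(F_0|\mathcal M)$. We iterate \eqref{one-step} and use $\sum_k\omega_k\le CV^{5/4}=C|\log\eps|^{3/4}$. The factor $V^{2C_1}$ in $\alpha^2$ is absorbed by the exponential, and \eqref{ent-bound} follows.
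\end{proof}

We can now state the main result.

\begin{theorem}\label{th-speed}
Let $s>0$ and let Assumption {\bf (F)} hold. There exist $C,\eps_0>0$, depending only on $s$, $T$ and $(\rho,u,\theta)$, with the following property. If $\eps\le\eps_0$ and Assumption {\bf (P)} holds, then the scheme of section \ref{sec-scheme} satisfies, for every $t_k\le T$,
\begin{multline}\label{speed}
\E\Big[\eps\,\|u_k^N-u(t_k)\|_{L^1}+\eps^2\|\rho_k^N-\rho(t_k)\|_{L^1}\\
+\eps^2\big\|e_k^N-\tfrac12|u(t_k)|^2-\tfrac32\theta(t_k)\big\|_{L^1}\Big]
\le e^{C|\log\eps|^{3/4}}\,\delta,
\end{multline}
where
\[
\delta=\eps^3+h+\frac1{\sqrt m}+\sqrt{\frac{H_0}N}.
\]
For $N$ independent particles with density $\mathcal M$, the last term of $\delta$ may be omitted.
\end{theorem}

\begin{proof}
Let $g=g_{k,s}$ and $\tilde\eta=\eta-Ng\,dx\,dv$. Let $b$ be one of the functions $1,v_1,v_2,v_3,e(v)$, so that $|b|\le2\jap v^2$. Put $\beta=\delta/64\le1/16$. By \eqref{laplace},
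\[
\log\E_ge^{\beta|\tilde\eta_D(b)|}\le\log2+Cm\beta^2 .
\]
The cells are independent under $\mathbb{P}_g$. Hence \eqref{ent} and \eqref{ent-bound} give
\begin{equation}\label{L1}
\frac1N\,\E_{F_k}\sum_D|\tilde\eta_D(b)|\le\frac{\cE(F_k|g)}{N\beta}+C\beta\le e^{C|\log\eps|^{3/4}}\delta .
\end{equation}
The left side is the expected $L^1$ distance between the field $\eta_{k,D}(b)/m$ and the cell averages of $\int bg\,dv$. By \eqref{Piphi} and \eqref{def-g}, with the fields taken at time $t_k$,
\begin{gather*}
\int g\,dv=1+\eps^2\rho+O(\eps^\infty),\qquad \int vg\,dv=\eps u+O(\eps^3),\\
\int e(v)g\,dv=\eps^2\Big(\frac12|u|^2+\frac32\theta\Big)+O(\eps^4).
\end{gather*}
Averaging the main terms over a cell changes them by $O(\eps h)$. This proves \eqref{speed}. The last assertion follows from Remark \ref{rem-iid}.
\end{proof}

\begin{corollary}\label{cor-proba}
Let Assumption {\bf (F)} hold. Start from $N$ independent particles with density $\mathcal M$. Take $1/h=\lceil N^{1/5}\rceil$ and $\eps=N^{-a}$, with $0<a<1/5$. Then, for every $b<\min(2a,\frac15-a)$,
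\[
\lim_{N\to\infty}\max_{t_k\le T}\mathbb{P}\big(\|u_k^N-u(t_k)\|_{L^1}\ge N^{-b}\big)=0 .
\]
If $a<1/10$, the same holds for $\rho_k^N-\rho(t_k)$ and for $e_k^N-\frac12|u(t_k)|^2-\frac32\theta(t_k)$, for every $b<\min(a,\frac15-2a)$.
\end{corollary}

\begin{proof}
We have $h\le N^{-1/5}\le\eps$ and $m\ge N^{2/5}/8$. So Assumption {\bf (P)} holds for large $N$, and $\delta\le C(N^{-3a}+N^{-1/5})$. Since $e^{C|\log\eps|^{3/4}}=N^{o(1)}$, the result follows from \eqref{speed} and Markov's inequality.
\end{proof}

\begin{remark}
Let $\nu_0,\kappa_0$ be the Chapman-Enskog coefficients of hard spheres, given by \eqref{coeff} with $R=L^{-1}$. For $\lambda>0$ we have $0\le\frac s2\coth\frac{s\lambda}2-\frac1\lambda\le\frac{s^2\lambda}{12}$, and the upper bound is asymptotically exact as $s\to0$. By the spectral theorem and dominated convergence,
\begin{align*}
\nu_s&=\nu_0+\frac{s^2}{120}\sum_{i,j}(A_{ij},LA_{ij})+o(s^2),\\
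\kappa_s&=\kappa_0+\frac{s^2}{36}\sum_i(B_i,LB_i)+o(s^2).
\end{align*}
Thus, in the hydrodynamic limit, the only effect of the splitting is to increase the two transport coefficients by terms of order $s^2$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BLUY} C. Bardos, C. D. Levermore, S. Ukai and T. Yang, Kinetic equations: fluid dynamical limits and viscous heating, \emph{Bull. Inst. Math. Acad. Sin. (N.S.)} 3 (2008).

\bibitem{BEM} O. Benois, R. Esposito and R. Marra, Navier-Stokes limit for a thermal stochastic lattice gas, \emph{J. Stat. Phys.} 96 (1999).

\bibitem{BBM} H. Bessaih, Z. Brze\'zniak and A. Millet, Splitting up method for the 2D stochastic Navier-Stokes equations, \emph{Stoch. PDE: Anal. Comp.} 2 (2014).

\bibitem{BM} H. Bessaih and A. Millet, Strong $L^2$ convergence of time numerical schemes for the stochastic 2D Navier-Stokes equations, \emph{IMA J. Numer. Anal.} 39 (2019).

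\bibitem{Bird} G. A. Bird, \emph{Molecular Gas Dynamics and the Direct Simulation of Gas Flows}, Oxford University Press, 1994.

\bibitem{BP} G. Borghi and L. Pareschi, Wasserstein convergence rates for stochastic particle approximation of Boltzmann models, arXiv:2504.10091.

\bibitem{BPS} P. Butt\`a, M. Pulvirenti and S. Simonella, From particle systems to the BGK equation, arXiv:2301.11702.

\bibitem{CIP} C. Cercignani, R. Illner and M. Pulvirenti, \emph{The Mathematical Theory of Dilute Gases}, Springer, 1994.

\bibitem{Dellar} P. J. Dellar, An interpretation and derivation of the lattice Boltzmann method using Strang splitting, \emph{Comput. Math. Appl.} 65 (2013).

\bibitem{DEL} A. De Masi, R. Esposito and J. L. Lebowitz, Incompressible Navier-Stokes and Euler limits of the Boltzmann equation, \emph{Comm. Pure Appl. Math.} 42 (1989).

\bibitem{DHM} Y. Deng, Z. Hani and X. Ma, Hilbert's sixth problem: derivation of fluid equations via Boltzmann's kinetic theory, arXiv:2503.01800.

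\bibitem{EMY} R. Esposito, R. Marra and H.-T. Yau, Navier-Stokes equations for stochastic particle systems on the lattice, \emph{Comm. Math. Phys.} 182 (1996).

\bibitem{GW} A. L. Garcia and W. Wagner, Time step truncation error in direct simulation Monte Carlo, \emph{Phys. Fluids} 12 (2000).

\bibitem{GMM} M. P. Gualdani, S. Mischler and C. Mouhot, Factorization of non-symmetric operators and exponential $H$-theorem, \emph{M\'em. Soc. Math. Fr.} 153 (2017).

\bibitem{Hadj} N. G. Hadjiconstantinou, Analysis of discretization in the direct simulation Monte Carlo, \emph{Phys. Fluids} 12 (2000).

\bibitem{JW} P.-E. Jabin and Z. Wang, Quantitative estimates of propagation of chaos for stochastic systems with $W^{-1,\infty}$ kernels, \emph{Invent. Math.} 214 (2018).

\bibitem{LP} M. Lachowicz and M. Pulvirenti, A stochastic system of particles modelling the Euler equation, \emph{Arch. Rational Mech. Anal.} 109 (1990).

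\bibitem{LLN} T. S. Lim, Y. Lu and J. Nolen, Quantitative propagation of chaos in a bimolecular chemical reaction-diffusion model, \emph{SIAM J. Math. Anal.} 52 (2020).

\bibitem{OVY} S. Olla, S. R. S. Varadhan and H.-T. Yau, Hydrodynamical limit for a Hamiltonian system with weak noise, \emph{Comm. Math. Phys.} 155 (1993).

\bibitem{QY} J. Quastel and H.-T. Yau, Lattice gases, large deviations, and the incompressible Navier-Stokes equations, \emph{Ann. of Math.} 148 (1998).

\bibitem{Temam} R. Temam, \emph{Navier-Stokes Equations and Nonlinear Functional Analysis}, SIAM, 1983.

\bibitem{Wagner} W. Wagner, A convergence proof for Bird's direct simulation Monte Carlo method for the Boltzmann equation, \emph{J. Stat. Phys.} 66 (1992).

\bibitem{Yau} H.-T. Yau, Relative entropy and hydrodynamics of Ginzburg-Landau models, \emph{Lett. Math. Phys.} 22 (1991).

\end{thebibliography}

\end{document}
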